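# A Littlewood–Richardson rule for the equivariant quantum cohomology of cominuscule flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a positive combinatorial rule for all structure constants of the torus-equivariant quantum cohomology ring of every cominuscule flag variety. Each constant is a sum over paths in an explicit graph, and each path contributes a product of distinct positive roots. Special cases are an equivariant and a quantum Littlewood–Richardson rule for the Lagrangian and maximal orthogonal Grassmannians, and a positive rule for multiplying factorial Schur $P$- and $Q$-functions. The proof uses a transition formula for Borel orbit closures in $X\times X$.

## 1. Introduction

The cominuscule varieties are the Grassmannians, the Lagrangian Grassmannians $LG$, the maximal orthogonal Grassmannians $OG$, the quadrics, and two varieties of types $E_6$ and $E_7$. For such a variety $X$, write the product of Schubert classes in $QH_T^*(X)$ as

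$$\sigma_\mu\star\sigma_\nu=\sum_{\lambda,d}N_{\mu\nu}^{\lambda,d}\,q^d\,\sigma_\lambda .$$

Graham [Gr] (for $d=0$) and Mihalcea [M1] proved that $N_{\mu\nu}^{\lambda,d}$ is a polynomial in the positive roots with nonnegative coefficients. The Littlewood–Richardson problem asks for a combinatorial formula exhibiting this positivity.

**Previous results.**

- *Ordinary cohomology.* For $OG$ the constants are the coefficients $f^\lambda_{\mu\nu}$ in products of Schur $P$-functions. Rules are due to Worley [Wo] and Stembridge [St], and Choi and Kwon [CK] derive Stembridge's rule from $\mathfrak q(n)$-crystals. Thomas and Yong [TY] gave a rule for all cominuscule varieties.
- *Type A.* Knutson and Tao [KT] gave an equivariant rule. Quantum rules follow from [BKT] together with [Co] or [BKPT]. Buch [Bu] proved an equivariant quantum rule.
- *$OG$ and $LG$.* There are quantum Pieri and Giambelli formulas [KrT] and a positive equivariant Pieri rule [LR]. Mihalcea's algorithm [M2] computes all the constants, but with subtraction and division. Robichaux, Yadav and Yong [RYY, §1.3] call the equivariant problem for these two spaces, already for $d=0$, "an important frontier to cross".

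**What is new.** Theorem 1 gives a positive rule for every $N_{\mu\nu}^{\lambda,d}$ and every cominuscule $X$. To my knowledge, for $OG$ and $LG$ no general positive rule was known in either the equivariant case or the quantum case.

**Method and credit.** The constants are the Schubert coefficients of a cycle in $X\times X$: the pairs of points lying on a degree $d$ curve that meets a Schubert variety. This cycle is zero or a single Borel orbit closure. We degenerate it one root at a time, and every component that appears is again an orbit closure.

Such degenerations go back to Vakil [Va] and Knutson [Kn], and our recurrence is modelled on the transition formula of Lascoux and Schützenberger [LS]. The orbits were studied by Smirnov [Sm] and Achinger–Perrin [AP]. Indexing them by orthogonal roots follows Richardson–Springer [RS], Panyushev [Pa] and Gandini–Maffei [GM].

## 2. The rule

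Let $G$ be a simple, simply connected complex group with Borel subgroup $B=TU$, roots $\Phi$ and Weyl group $W$. Let $\omega$ be a minuscule coweight and $X=G/P$ the associated variety. Thus $\langle\gamma,\mu\rangle\in\{0,\pm1\}$ for all $\gamma\in\Phi$ and $\mu\in W\omega$.

Each $\mu\in W\omega$ gives a $T$-fixed point $p_\mu$, whose stabilizer has the roots $\gamma$ with $\langle\gamma,\mu\rangle\ge0$. Put

$$I(\mu)=\{\gamma\in\Phi^+:\langle\gamma,\mu\rangle=-1\},\qquad \ell(\mu)=|I(\mu)|.$$

The Schubert variety $X_\mu=\overline{Bp_\mu}$ has dimension $\ell(\mu)$. The class $\sigma_\mu=[\overline{B^-p_\mu}]$ restricts at $p_\mu$ to the product of the roots in $I(\mu)$.

### 2.1 States

A **state** is a triple $z=(\mu,\nu,S)$, where $\mu,\nu\in W\omega$ and $S\subseteq I(\mu)\cap I(\nu)$ consists of pairwise orthogonal roots. Define

$$D(z)=\{\gamma\in (I(\mu)\cap I(\nu))\setminus S:\ \gamma-\beta\notin\Phi^+\text{ for all }\beta\in S\},$$

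$$\dim z=\ell(\mu)+\ell(\nu)-|D(z)|.$$

The state is **terminal** if $D(z)=\emptyset$. The **type** of a root $\gamma$ is the pair $(\langle\gamma,\mu\rangle,\langle\gamma,\nu\rangle)$. If $w\in W$ and $wS\subseteq\Phi^+$, then $wz=(w\mu,w\nu,wS)$ is a state.

### 2.2 The initial state

Let $R=\{\gamma:\langle\gamma,\omega\rangle=1\}$. The degree of $q$ is $c=\sum_{\gamma\in R}\langle\gamma,\theta^\vee\rangle$, for any long root $\theta\in R$.

Let $\theta_1,\dots,\theta_r$ be the Kostant cascade in $R$. This is a maximal set of orthogonal long roots in $R$ for which every $h_d=\theta_1^\vee+\dots+\theta_d^\vee$ is dominant. Let $w_\lambda$ be the shortest element of $W$ with $w_\lambda\omega=\lambda$. For $0\le d\le r$ put

$$z_{\lambda,d}=w_\lambda\,(\omega-h_d,\ \omega-h_d,\ \{\theta_1,\dots,\theta_d\}).$$

Call $(\lambda,d)$ **admissible** if $d\le r$, the roots $w_\lambda\theta_1,\dots,w_\lambda\theta_d$ are positive, and $\dim z_{\lambda,d}=\ell(\lambda)+dc$. The pair $(\lambda,0)$ is always admissible, and $z_{\lambda,0}=(\lambda,\lambda,\emptyset)$.

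### 2.3 Sweeping

Fix a total order $\prec$ on $\Phi^+$ refining height. The **pivot** of a nonterminal state $z$ is the largest root $\alpha\in D(z)$. Let $E=\{\beta\in S:(\alpha,\beta)\ne0\}$. This set has at most two elements. The **sweep** of $z$ is

$$z^+=(\mu,\nu,\ (S\setminus E)\cup\{\alpha\}\cup A),$$

where

- $A=\{s_{\beta_2-\alpha}\beta_1\}$ if $E=\{\beta_1,\beta_2\}$ with $|\beta_1|\ge|\beta_2|$;
- $A=\{2\beta-\alpha\}$ if $E=\{\beta\}$ and $\beta$ is shorter than $\alpha$;
- $A=\emptyset$ otherwise.

In types ADE the first case reads $A=\{\beta_1+\beta_2-\alpha\}$, and the second does not occur.

### 2.4 Poles

To a state $z=(\mu,\nu,S)$ and a root $\alpha\in S$ we attach a formal sum of states $\Pi(z,\alpha)$.

**In types ADE**, which include $OG$, normalize $(\gamma,\gamma)=2$ and identify roots with coroots. Then $\Pi(z,\alpha)$ is the sum of the distinct states **of dimension $\dim z-1$** obtained by one of the following moves.

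- **Collapse.** Form $(s_\alpha\mu,\nu,S\setminus\alpha)$ or $(\mu,s_\alpha\nu,S\setminus\alpha)$.
- **Shrink.** Form $s_\gamma z$, where $\gamma,\alpha-\gamma\in\Phi^+$ and $s_\gamma S\subseteq\Phi^+$.
- **Split.** Write $\alpha=\beta_1+\gamma+\beta_2$, where $\beta_1,\gamma,\beta_2$ are positive roots forming an $A_3$ chain in this order and $\gamma$ has type $\pm(1,-1)$. Replace $\alpha$ by $\beta_1,\beta_2$, and apply $s_\gamma$ to whichever of $\mu,\nu$ pairs to $-1$ with $\gamma$.

**In all types**, $\Pi$ is given by the following subtraction-free recursion. Section 8 proves that the two descriptions agree in types ADE.

Put $\tau=\prod_{\beta\in S}s_\beta$ and $m(\gamma)=\sum_{\beta\in S}\langle\gamma,\beta^\vee\rangle$. A root is **real** if it lies in the span of $S$. A non-real root $\gamma$ is an **ascent** of $z$ if either

- its type is $(1,0)$, $(0,1)$ or $(1,1)$; or
- its type is $(0,0)$, it is not orthogonal to $S$, and either $m(\gamma)=1$, or $m(\gamma)=0$ and $\tau\gamma>0$.

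It is a **descent** if $-\gamma$ is an ascent. For a simple root $\delta$, define a linear operator by

$$\partial_\delta z=\begin{cases}
s_\delta z&\text{if $\delta$ is an ascent},\\
(s_\delta\mu,\nu,S\cup\delta)&\text{if $\delta$ has type }(1,-1),\\
(\mu,s_\delta\nu,S\cup\delta)&\text{if $\delta$ has type }(-1,1),\\
2\,(\mu,\nu,(S\setminus\beta)\cup\{\beta\pm\delta\})&\text{if $\delta$ has type $(0,0)$, }\ \beta\in S,\ \delta\perp\beta,\ \beta+\delta\in\Phi,\\
0&\text{otherwise.}\end{cases}$$

Define $\Pi(z,\alpha)$ by the first clause that applies.

- **(R1)** If $\alpha$ is simple, it is the sum of the two collapses.
- **(R2)** If $z$ has a simple descent $\delta$, it is $\max(0,\langle\alpha,\delta^\vee\rangle)\,s_\delta z+\partial_\delta\Pi(s_\delta z,s_\delta\alpha)$.
- **(R3)** Otherwise there is a unique $\beta\in S$ with $\frac12(\alpha-\beta)$ simple. Then $\Pi(z,\alpha)$ is the state obtained by replacing $\alpha,\beta$ with $\frac12(\alpha+\beta)$.

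We will see that the recursion terminates and that any choice of descent may be used.

### 2.5 The theorem

Form a directed graph on the states. A nonterminal state $z$ with pivot $\alpha$ has

- one edge $z\to z^+$ of weight $\alpha$;
- one edge $z\to y$ of weight $1$ for each term $y$ of $\Pi(z^+,\alpha)$, counted with multiplicity.

The weight of a path is the product of its edge weights.

**Theorem 1.** *Let $X$ be cominuscule. If $(\lambda,d)$ is not admissible, then $N_{\mu\nu}^{\lambda,d}=0$. Otherwise*

$$N_{\mu\nu}^{\lambda,d}=\sum_{\pi}\operatorname{wt}(\pi),$$

*where $\pi$ runs over the paths from $z_{\lambda,d}$ to a terminal state of the form $(\mu,\nu,S)$. Pivots strictly decrease along every path. Hence each path has at most $|\Phi^+|$ edges, and its weight is a product of distinct positive roots.*

In particular, the ordinary three-point Gromov–Witten invariants count the paths that use no sweep edge.

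### 2.6 Schur $P$- and $Q$-functions

For $OG(n+1,2n+2)$, the positive roots are $t_j\pm t_i$ with $0\le i<j\le n$. Pad a strict partition $\lambda$ with a zero part, if necessary, to make its length even. It corresponds to the coweight with $-\frac12$ in the positions $\lambda_i$ and $+\frac12$ elsewhere. Setting $t_0=0$ gives the rule for $OG(n,2n+1)$.

For $LG(n,2n)$, use the indices $1,\dots,n$, add the roots $2t_j$, and do not pad.

Factorial Schur $P$- and $Q$-functions represent the equivariant Schubert classes of these spaces [IN]. So the case $d=0$, with $n$ large, is a positive rule for their products.

**Example.** In $OG(4,8)$ take $\lambda=(3,1)$ and $d=0$. The initial state $z=(31,31,\emptyset)$ has pivot $t_3+t_1$. Its edges of weight $1$ lead to

$$(\emptyset,31,\emptyset),\quad(31,\emptyset,\emptyset),\quad u=(21,21,\{t_2+t_1\}),\quad v=(3,3,\{t_3+t_0\}).$$

Both $u$ and $v$ have an edge of weight $1$ to the terminal state $(2,2,\{t_2-t_1\})$. This gives $f^{31}_{2,2}=2$.

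Two paths end at $(2,21,\emptyset)$:

$$z\xrightarrow{\,t_3+t_1\,}z^+\to u^+\to(2,21,\emptyset),\qquad z\to u\xrightarrow{\,t_2-t_0\,}u^+\to(2,21,\emptyset).$$

Thus $N_{2,21}^{31,0}=(t_3+t_1)+(t_2-t_0)$. This agrees with the value given by localization,

$$\frac{(t_3+t_1)(t_3-t_0)-(t_2+t_1)(t_2-t_0)}{t_3-t_2}.$$

### 2.7 Results used

Besides standard facts on algebraic groups and Schubert varieties, we use three results.

- **(F1)** The space of stable maps $\overline M_{0,3}(X,d)$ is an irreducible projective variety of dimension $\dim X+dc$ [FP, KP].
- **(F2)** In non-equivariant quantum cohomology, the product of the point class with a Schubert class is $q^e$ times a Schubert class, with $e\le r$ [CMP, §3].
- **(F3)** In types ADE, all $B$-orbit closures in $X\times X$ are normal [AP, Theorem 1]. This is used only in Section 8.

## 3. States and orbits

Fix a state $z=(\mu,\nu,S)$. Two roots that pair to $-1$ with $\mu$ cannot sum to a root, so their inner product is nonnegative. In particular, the $SL_2$-subgroups attached to the roots in $S$ commute.

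For $S'\subseteq S$ we have $\mu+\sum_{\beta\in S'}\beta^\vee\in W\omega$. Hence every root $\gamma$ satisfies

$$\Big|\langle\gamma,\mu\rangle+\sum_{\beta\in S'}\langle\gamma,\beta^\vee\rangle\Big|\le1,\qquad\text{and likewise for }\nu. \tag{1}$$

Since $\Phi$ is not of type $G_2$, two roots with positive inner product never sum to a root.

**Lemma 2.**

1. *We have $\sum_{\beta\in S}|\langle\gamma,\beta^\vee\rangle|\le2$. Roots of type $\pm(1,-1)$ are orthogonal to $S$. For $\gamma$ of type $(0,0)$, the numbers $\langle\gamma,\beta^\vee\rangle$ vanish apart from at most one $+1$ and at most one $-1$.*
2. *Every real root is $\pm\beta$ or $\frac12(\pm\beta\pm\beta')$ with $\beta,\beta'\in S$. The second form requires two root lengths, with $\beta,\beta'$ long. No real root lies in $D(z)$.*
3. *If $\gamma$ has type $(0,0)$, then $\gamma+\beta$ is a root for at most one $\beta\in S$. If this $\beta$ is orthogonal to $\gamma$, then $\gamma\perp S$.*

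*Proof.* Part 1 follows from (1).

A real root equals $\frac12\sum\langle\gamma,\beta^\vee\rangle\beta$, which gives the stated forms, and comparing norms gives the statement on lengths. A real root of type $(-1,-1)$ outside $S$ is $\gamma=\frac12(\beta+\beta')$. One of the opposite roots $\gamma-\beta$, $\gamma-\beta'$ is positive, so $\gamma\notin D(z)$.

For part 3, suppose $\gamma+\beta$ is a root. It pairs to $-1$ with $\mu$, so $(\gamma,\beta')\ge0$ for $\beta'\in S\setminus\beta$. If $\gamma\perp\beta$, then $\beta-\gamma$ is also a root, and we get $\gamma\perp S$. If both $\gamma+\beta$ and $\gamma+\beta'$ are roots, then $(\gamma,\beta)$ and $(\gamma,\beta')$ are nonnegative, hence zero. The roots $\beta+\gamma$ and $\beta'-\gamma$ then have negative inner product, a contradiction. ∎

Choose root vectors $e_\gamma$, and write $u_\gamma(t)=\exp(te_\gamma)$ for the elements of the root subgroup $U_\gamma$. Put

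$$e_S=\sum_{\beta\in S}e_\beta,\qquad x_z=(p_\mu,\exp(e_S)p_\nu),\qquad Z(z)=\overline{Bx_z}\subseteq X\times X,$$

with $B$ acting diagonally. Rescaling the $e_\beta$ moves $x_z$ within its $T$-orbit.

For an upper set $I$ of $(\Phi^+,\prec)$, the group $U_I=\prod_{\gamma\in I}U_\gamma$ is normal in $B$.

**Lemma 3.**

1. *$\dim Z(z)=\dim z$. If $z$ is terminal, then $Z(z)=X_\mu\times X_\nu$.*
2. *$Z(z)$ determines $\mu$, $\nu$ and the span of $S$. In types ADE it determines $z$.*
3. *$Z(z)$ is stable under $1\times U_I$ if and only if $D(z)\cap I=\emptyset$.*

*Proof.* The exponential identifies the cell $Bp_\nu$ with the abelian Lie algebra $\mathfrak a=\operatorname{span}\{e_\gamma:\gamma\in I(\nu)\}$. An element $v\in\mathfrak b$ gives a tangent vector at $e_S$, namely the projection of $\exp(-\operatorname{ad}e_S)v$ to $\mathfrak a$.

The stabilizer of $p_\mu$ in $\mathfrak b$ is spanned by $\mathfrak t$ and the positive root vectors $e_\gamma$ with $\langle\gamma,\mu\rangle\geq0$. They contribute as follows.

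- $\mathfrak t$ gives the span of the $e_\beta$, $\beta\in S$.
- Types $(0,-1)$ and $(1,-1)$ give the $e_\gamma$ with $\gamma\in I(\nu)\setminus I(\mu)$. Type $(1,0)$ gives combinations of these, and type $(0,1)$ gives zero.
- Type $(0,0)$ gives $[e_\gamma,e_S]$. By Lemma 2(3), these span the same space as the $e_{\gamma+\beta}$ with $\beta\in S$ and $\gamma+\beta\in\Phi$.
- Type $(1,1)$ gives $\frac12[e_S,[e_S,e_\gamma]]$. This is nothing new, since $[e_S,e_\gamma]$ is a combination of positive root vectors of type $(0,0)$.

So the tangent vectors to $Bx_z$ with zero first component form the space $\operatorname{span}\{e_\gamma:\gamma\in I(\nu)\setminus D(z)\}$. This proves part 1.

Only $\mathfrak t$ contributes to the coordinates $e_\beta$, $\beta\in S$. Hence the Lie algebra of the stabilizer of $x_z$ in $B$ has image $S^\perp$ in $\mathfrak b/\mathfrak u=\mathfrak t$. This image depends only on the orbit. With Lemma 2(2), this proves part 2.

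If $\gamma\in D(z)\cap I$, then $(0,e_\gamma)$ is not tangent to the orbit, so $Z(z)$ is not stable. If $D(z)\cap I=\emptyset$, all tangent vectors coming from $1\times U_I$ are tangent to $Bx_z$. The orbit of $x_z$ under the connected group $(1\times U_I)B$ then has dimension $\dim z$, so its closure is $Z(z)$. ∎

## 4. Minimal parabolic subgroups

Let $\gamma>0$ be non-real with $s_\gamma S\subseteq\Phi^+$. Suppose that $\gamma$ is simple or that $\Phi$ is of type ADE. Then

$$\gamma\text{ is a descent of }z\iff\gamma\text{ is an ascent of }s_\gamma z. \tag{2}$$

Indeed, passing to $s_\gamma z$ negates the type of $\gamma$ and the number $m(\gamma)$, and replaces $\tau\gamma$ by $-s_\gamma\tau\gamma$. When the sign of $\tau\gamma$ matters, $s_\gamma$ preserves it: we have $\tau\gamma\neq\pm\gamma$, and in types ADE we have $\tau\gamma\perp\gamma$.

**Lemma 4.** *If $\gamma$ is an ascent of $z$, the Lie algebra of the stabilizer of $x_z$ in $G$ contains an element $e_\gamma+v$. Here either $v$ is a combination of the $e_{\gamma+\beta}$ with $\beta\in S$, or $\gamma$ has type $(0,0)$, $m(\gamma)=0$, and $v$ is a multiple of $e_{\tau\gamma}$.*

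*Proof.* For types $(0,1)$, $(1,0)$ and $(1,1)$, take $v=0$, $[e_S,e_\gamma]$ and $\frac12[e_S,e_\gamma]$ respectively. In each case $e_\gamma+v$ fixes $p_\mu$, and $\exp(-\operatorname{ad}e_S)(e_\gamma+v)$ fixes $p_\nu$.

For type $(0,0)$ it suffices to commute with $e_S$. If $m(\gamma)=1$, then $e_\gamma$ does so by Lemma 2. If $m(\gamma)=0$, then $\tau\gamma=\gamma+\beta-\beta'$ for some $\beta,\beta'\in S$. By Lemma 2(3), both $[e_\gamma,e_S]$ and $[e_{\tau\gamma},e_S]$ are nonzero multiples of $e_{\gamma+\beta}$. ∎

Extend $z\mapsto Z(z)$ linearly, with values in algebraic cycles. Let $P_\delta\supset B$ be the minimal parabolic subgroup of a simple root $\delta$.

**Lemma 5.** *The action map pushes the cycle $[P_\delta\times_BZ(z)]$ forward to $Z(\partial_\delta z)$.*

*Proof.* Let $H$ be the image of the stabilizer of $x_z$ in $P_\delta$ in the group $\operatorname{Aut}(B\backslash P_\delta)=PGL_2$. The $B$-orbits in $P_\delta x_z$ correspond to the $H$-orbits on $\mathbb P^1$. Let $x_z$ and $s_\delta x_z$ correspond to $0$ and $\infty$. The fibre of $P_\delta\times_BBx_z\to P_\delta x_z$ is $H\cdot0$. So the pushforward vanishes when $H\cdot 0$ is infinite.

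Suppose $\delta$ is real. If $\delta\in S$, then $e_{-\delta}+\frac12[e_S,e_{-\delta}]$ fixes $x_z$, as in Lemma 4. If $\delta=\frac12(\beta'-\beta)$, then some $e_{-\delta}+ae_\delta$ commutes with $e_S$. In both cases $H\cdot0$ is infinite.

Suppose $\delta$ is not real. Then $H$ contains the torus $\bar T$ fixing $0$ and $\infty$. So $H$ is $\bar T$, its normalizer, a Borel subgroup, or $PGL_2$. There are five cases.

- *$\delta$ is a descent.* By Lemma 4, $H$ contains the image of $U_{-\delta}$, so $H\cdot0$ is infinite.
- *$\delta$ is an ascent.* By Lemma 4, $H$ contains the stabilizer of $0$. The orbits of $z$ and $s_\delta z$ differ by Lemma 3(2). So $H$ equals that stabilizer, the degree is $1$, and $s_\delta z$ gives the dense orbit.
- *$\delta$ has type $\pm(1,-1)$.* The $SL_2$ of $\delta$ commutes with $\exp(e_S)$. Its orbit through $x_z$ meets the three distinct $B$-orbits of $z$, $s_\delta z$ and $\partial_\delta z$. So $H=\bar T$, the degree is $1$, and the third orbit is dense.
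- *$\delta\perp S$ has type $(0,0)$ and no $\beta+\delta$ is a root.* Then $U_{-\delta}$ fixes $x_z$, so $H\cdot0$ is infinite.
- *$\delta\perp S$ has type $(0,0)$ and $\beta+\delta$ is a root.* Since $s_\delta z=z$, the group $H$ contains the normalizer of $\bar T$. The element $u_{-\delta}(1)$ adds a nonzero multiple of $e_{\beta-\delta}$ to $e_S$. An element of $U_\delta$ then removes $e_\beta$ and creates $e_{\beta+\delta}$, by completing the square. This is the state in the definition of $\partial_\delta z$, and its orbit is different by Lemma 3(2). So $H$ is the normalizer and the degree is $2$. ∎

By (2) and Lemma 5, reflecting in a simple descent lowers the dimension by one. Hence the recursion (R2) terminates.

**Lemma 6.** *Suppose $z$ has no simple descent. Then $z$ is terminal. If $\alpha\in S$ is not simple, there are $\beta_1,\dots,\beta_k\in S$ such that*

$$K=\{\beta_1,\ \tfrac12(\beta_2-\beta_1),\ \dots,\ \tfrac12(\beta_k-\beta_{k-1})\}$$

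*is a connected component, of type $C_k$, of the set of real simple roots, and $\alpha=\beta_i$ for some $i\ge2$. In particular, in types ADE every root of $S$ is simple.*

*Proof.* Put $\xi=\mu+\nu+\sum_{\beta\in S}\beta^\vee$. It is orthogonal to $S$, so it is fixed by $\tau$.

Let $\delta$ be a non-real simple root of type $(a,b)$. We claim that $\langle\delta,\xi\rangle=a+b+m(\delta)\ge0$, and that equality implies $\tau\delta>0$.

- If $\delta$ is not an ascent, then $\delta\perp S$ and $a+b=0$, so the claim holds.
- For an ascent of type $(0,0)$, the claim is the definition.
- For any other ascent, (1) shows that the negative terms of $m(\delta)$ total at least $-(a+b)$. Equality in the claim forces $m(\delta)$ to have no positive terms, and then $\tau\delta>0$.

Thus $\xi$ is dominant. If $\langle\delta,\xi\rangle>0$, then $\langle\tau\delta,\xi\rangle>0$, so again $\tau\delta>0$.

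Let $J$ be the set of real simple roots. We have shown that $\tau$ negates $J$ and keeps all other simple roots positive. Hence $\tau$ is the longest element of $W_J$, and the real roots form the standard subsystem $\Phi_J$. By Lemma 2(2), a component of $\Phi_J$ of rank $k\geq2$ has type $C_k$, and its positive long roots lie in $S$. This gives the statement about $\alpha$.

Finally, let $\gamma\in I(\mu)\cap I(\nu)$ be non-real. Since $0\le\langle\gamma,\xi\rangle=m(\gamma)-2$, some $\gamma-\beta$ is a root. It is positive, because $\beta\in\Phi_J$ and $\gamma\notin\Phi_J$. So $D(z)=\emptyset$. ∎

## 5. Poles of semi-invariant functions

The **polar cycle** of a rational function on a variety is the pushforward of its polar divisor from the normalization. It can be computed on any normal proper birational model.

We will use the $SL_2$ identity

$$u_{-\gamma}(t)=u_\gamma(t^{-1})\,\gamma^\vee(t^{-1})\,\dot s_\gamma\,u_\gamma(t^{-1}), \tag{3}$$

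where $\dot s_\gamma$ represents $s_\gamma$ and the root vectors are suitably normalized.

**Proposition 7.** *For $\alpha\in S$ there is a rational function $f_\alpha$ on $Z(z)$ with $f_\alpha(bx_z)=\alpha(b)$ for all $b\in B$. Its polar cycle is $Z(\Pi(z,\alpha))$, with $\Pi$ given by (R1)–(R3).*

*Proof.* We use induction on $\dim z$. It suffices to construct a nonzero $B$-semi-invariant function of weight $\alpha$ with the stated poles.

*(R1).* Let $z_1,z_2$ be the two collapses, so that $\partial_\alpha z_j=z$. By Lemma 5, $P_\alpha\times_BZ(z_j)\to Z(z)$ is birational. Projection to $P_\alpha/B=\mathbb P^1$, with $B/B$ placed at infinity, gives a rational function $g_j$ with polar cycle $Z(z_j)$. Both functions satisfy $g_j(bx)=\alpha(b)g_j(x)+a(b)$ with the same $a(b)$. Since $Z(z_1)\neq Z(z_2)$, the difference $g_1-g_2$ is nonzero, has weight $\alpha$, and has polar cycle $Z(z_1)+Z(z_2)$.

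*(R2).* Let $Y$ be the normalization of $Z(s_\delta z)$, and let $f=f_{s_\delta\alpha}$ on $Y$. The map $P_\delta\times_BY\to Z(z)$ is birational. On the open set $U_\delta\dot s_\delta\times Y$, put $F(u\dot s_\delta,y)=f(y)$. This function is semi-invariant of weight $\alpha$.

By Lemma 5, its poles meeting this open set push forward to $Z(\partial_\delta\Pi(s_\delta z,s_\delta\alpha))$. By (3),

$$F(u_{-\delta}(t),y)=t^{-\langle\alpha,\delta^\vee\rangle}f(y).$$

So $F$ has order $-\langle\alpha,\delta^\vee\rangle$ along the remaining divisor $Y$.

*(R3).* Use the notation of Lemma 6, so that $Z(z)=X_\mu\times X_\nu$ and $\alpha=\beta_i$. Let $P_K$ be the parabolic subgroup of $K$, with Levi factor $L_K$. It preserves $X_\mu$, since the roots in $K$ pair nonpositively with $\mu$. The open orbit $P_Kp_\mu$ is a bundle of affine spaces over $L_Kp_\mu\cong Q:=LG(k,2k)$. The same holds for $\nu$.

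The big cell of $Q$ consists of the symmetric $k\times k$ matrices. On $Q\times Q$, let $\Delta_j$ be the leading principal $j\times j$ minor of the difference of the two matrices. It is semi-invariant of weight $\beta_1+\dots+\beta_j$. It is linear in the Plücker coordinates of each factor and nonconstant in each, so it has simple poles on both boundary divisors. Therefore $\Delta_i/\Delta_{i-1}$ has weight $\alpha$, and its polar divisor is the prime divisor $\{\Delta_{i-1}=0\}$.

Pull this function back to $Z(z)$. Let $Y\subset X_\mu$ be a prime divisor outside $P_Kp_\mu$. Since $X_\mu$ is normal, the equivariant rational map $X_\mu\dashrightarrow Q$ is defined generically on $Y$. Since $Y$ is $P_K$-stable, it dominates $Q$. So the pullback has no pole along $Y\times X_\nu$, and the same holds for the second factor.

Its polar cycle is thus the closure of the preimage of $\{\Delta_{i-1}=0\}$, a prime divisor. This divisor contains $x_y$, where $y$ is the state in (R3). For $\delta=\frac12(\beta_i-\beta_{i-1})$ we have $\partial_\delta y=2z$, so $\dim y=\dim z-1$. Hence the divisor is $Z(y)$. ∎

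## 6. The transition formula

**Theorem 8.** *Let $z$ have pivot $\alpha$. In the $T$-equivariant cohomology of $X\times X$,*

$$[Z(z)]=\alpha\,[Z(z^+)]+[Z(\Pi(z^+,\alpha))]. \tag{4}$$

*For every state $y$ on the right, all roots of $D(y)$ are smaller than $\alpha$.*

*Proof.* Write $u(t)=(1,u_\alpha(t))\in G\times G$.

**Step 1: for $t\ne0$, the point $u(t)x_z$ lies in $Bx_{z^+}$.**

This point is $(p_\mu,\exp(te_\alpha+e_S)p_\nu)$. For $\beta\in E$, the difference $\beta-\alpha$ is a root of type $(0,0)$. It is positive because $\alpha\in D(z)$. Its root subgroup fixes $p_\mu$ and $p_\nu$, and by Lemma 2(3) it fixes $e_{\beta'}$ for $\beta'\in S\setminus E$.

If $E=\emptyset$ there is nothing to prove. Otherwise Lemma 2(1) leaves the four cases below. The case of a short $\alpha$ and two long roots in $E$ is excluded, since $\alpha$ would be real.

- *$E=\{\beta\}$ and $\langle\alpha,\beta^\vee\rangle=1$.* An element of $U_{\beta-\alpha}$ removes $e_\beta$.
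- *$E=\{\beta_1,\beta_2\}$ and all three roots have equal length.* An element of $U_{\beta_1-\alpha}$ removes $e_{\beta_1}$ and creates a nonzero multiple of $e_{\beta_1+\beta_2-\alpha}$. An element of $U_{\beta_2-\alpha}$ then removes $e_{\beta_2}$.
- *$E=\{\beta\}$ and $\langle\alpha,\beta^\vee\rangle=2$.* The roots span a system $C_2$. Regard the root vectors as quadratic monomials, with $e_\alpha=a^2$ and $e_\beta=ab$, and use
$$ta^2+ab=t\big(a+\tfrac b{2t}\big)^2-\tfrac{b^2}{4t}.$$
- *$E=\{\beta_1,\beta_2\}$ with $\beta_1$ long and $\alpha,\beta_2$ short.* The roots span a system $C_3$. With $e_\alpha=ab$, $e_{\beta_1}=a^2$ and $e_{\beta_2}=bg$, use
$$tab+a^2+bg=t\big(a+\tfrac gt\big)\big(b+\tfrac at-\tfrac g{t^2}\big)+\tfrac{g^2}{t^2}.$$

The substitutions in the last two cases lie in the group generated by the $U_{\beta-\alpha}$, $\beta\in E$. In every case the surviving roots are positive and pairwise orthogonal, and they are the roots of $z^+$.

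**Step 2: the family.**

Put $Z=Z(z)$. Let $\Gamma\subset\mathbb P^1\times X\times X$ be the closure of $\{(t,u(t)x):t\in\mathbb A^1,\ x\in Z\}$. Over $\mathbb A^1$ it is isomorphic to $\mathbb A^1\times Z$, so its fibre $\Gamma_0$ is $Z$.

By Lemma 3(3), $Z$ is stable under $1\times U_{\succ\alpha}$. The group $B$ acts on $U_{\succeq\alpha}/U_{\succ\alpha}$ by the character $\alpha$. Hence $\Gamma$ is stable under two groups:

- $B$, acting on $\mathbb P^1$ by scaling through $\alpha$;
- $1\times U_{\succeq\alpha}$, acting on $\mathbb P^1$ by translations.

The image of $\Gamma$ in $X\times X$ is irreducible, $B$-stable, and of dimension at most $\dim Z+1$. By Step 1 it contains $Z(z^+)$, and letting $t\to0$ shows $Z(z^+)\supseteq Z$. This last inclusion is strict by Lemma 3(2), since $\alpha$ is not real for $z$. So the image is $Z(z^+)$, and $\Gamma\to Z(z^+)$ is generically finite.

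It follows that $\Gamma$ has a dense $B$-orbit. The functions $t$ and $f_\alpha$ on $\Gamma$ have the same weight, so they are proportional. Thus $\Gamma\to Z(z^+)$ is birational, and the fibre $\Gamma_\infty$ pushes forward to the polar cycle of $f_\alpha$.

**Step 3: conclusion.**

In $H_T^*(\mathbb P^1)$ we have $[0]=\alpha+[\infty]$. Pull this back to $\Gamma$, push it to $X\times X$, and apply Proposition 7. This gives (4).

The variety $\Gamma$ and each component of $\Gamma_\infty$ are stable under the connected group $1\times U_{\succeq\alpha}$. So are their images in $X\times X$. The last assertion follows from Lemma 3(3). ∎

## 7. Proof of Theorem 1

Let $M_\lambda=\mathrm{ev}_3^{-1}(X_\lambda)\subseteq\overline M_{0,3}(X,d)$, and consider the cycle

$$C_{\lambda,d}=(\mathrm{ev}_1,\mathrm{ev}_2)_*[M_\lambda].$$

The bases $\sigma_\mu$ and $[X_\mu]$ are dual. So the definition of the quantum product gives

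$$[C_{\lambda,d}]=\sum_{\mu,\nu}N_{\mu\nu}^{\lambda,d}\,[X_\mu\times X_\nu]. \tag{5}$$

**Proposition 9.** *If $(\lambda,d)$ is admissible, then $C_{\lambda,d}=Z(z_{\lambda,d})$. Otherwise $C_{\lambda,d}=0$.*

*Proof.* First take $\lambda=\omega$, so that $X_\lambda$ is a point. The map $\mathrm{ev}_3$ identifies $\overline M_{0,3}(X,d)$ with $G\times_PM_\omega$. By (F1) and the connectedness of $P$, the variety $M_\omega$ is irreducible of dimension $dc$.

If $d>r$, then (F2) shows that the effective cycle $C_{\omega,d}$ has zero class in ordinary cohomology. So it is zero.

Let $d\le r$, and put $\kappa=\omega-h_d$ and $z=z_{\omega,d}$. The curve $t\mapsto\exp(t\sum_{i\le d}e_{-\theta_i})p_\omega$ has degree $d$. It passes through $p_\omega$, through $p_\kappa$, and through a point $\exp(\sum a_ie_{\theta_i})p_\kappa$ with all $a_i\ne0$. So the image of $M_\omega$ contains $Z(z)$.

We claim that $\dim z\ge dc$. Let $R_j=\{\gamma\in R:\langle\gamma,h_d\rangle=j\}$. Only $j=0,1,2$ occur, so $dc=|R_1|+2|R_2|$.

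- The disjoint sets $R_2$ and $-\tau R_1$ lie in $I(\kappa)$. Their elements pair to $-1$ with $\kappa$, and they are positive because they pair positively with the dominant $h_d$. So $\ell(\kappa)\ge|R_1|+|R_2|$.
- Let $\gamma\in R_2$ be different from all the $\theta_i$. Then $\langle\gamma,\theta_i^\vee\rangle=\langle\gamma,\theta_j^\vee\rangle=1$ for some $i<j\le d$. The root $\gamma-\theta_j$ pairs to $1$ with $h_i$, so it is positive. Hence $R_2\cap D(z)=\emptyset$.

Therefore $\dim z=\ell(\kappa)+|I(\kappa)\setminus D(z)|\ge dc$, as claimed.

It follows that $\dim z=dc$ and that $C_{\omega,d}$ is a positive multiple of $Z(z)$. By (F2), all its non-equivariant coefficients in (5) are $0$ or $1$. So the multiple is $1$.

Now let $w_\lambda=s_{\delta_1}\cdots s_{\delta_k}$ be reduced, so that $k=\ell(\lambda)$. The Bott–Samelson map to $X_\lambda$ is birational. Its base change $P_{\delta_1}\times_B\cdots\times_BP_{\delta_k}\times_BM_\omega\to M_\lambda$ is therefore birational too. Thus $C_{\lambda,d}=0$ for $d>r$, and for $d\le r$ Lemma 5 gives

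$$C_{\lambda,d}=Z(\partial_{\delta_1}\cdots\partial_{\delta_k}z_{\omega,d}).$$

On a state with equal coweights and only long roots, each $\partial_\delta$ is either zero, or acts as $s_\delta$ and raises the dimension by one. So if $C_{\lambda,d}\ne0$, then $(\lambda,d)$ is admissible and $C_{\lambda,d}=Z(z_{\lambda,d})$.

Conversely, suppose $(\lambda,d)$ is admissible. Since the word is reduced, each of its suffixes keeps $\theta_1,\dots,\theta_d$ positive. A simple reflection $s_\delta$ raises the dimension of a state $y$ by at most one, because $x_{s_\delta y}\in P_\delta x_y$. It does not raise it when $\partial_\delta y=0$, since then $Z(y)$ is $P_\delta$-stable. The total increase is $k$, so no step is zero. ∎

To prove Theorem 1, apply (4) repeatedly, starting from $z_{\lambda,d}$. By Theorem 8 the pivots strictly decrease, so the process ends at terminal states. By Lemma 3(1), a terminal state $(\mu,\nu,S)$ has class $[X_\mu\times X_\nu]$. These classes form a basis. Comparing coefficients with (5) and using Proposition 9 proves the theorem. ∎

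## 8. The three moves in types ADE

It remains to show that the moves of §2.4 give the same $\Pi$ as the recursion. Let $\Phi$ be simply laced.

First, a split does produce a state. Suppose $\gamma$ has type $(1,-1)$. Since all pairings lie in $\{0,\pm1\}$, both $\beta_i$ have type $(-1,0)$. They acquire type $(-1,-1)$ when $\nu$ is replaced by $\nu+\gamma$. For $\beta\in S\setminus\alpha$, the numbers $(\beta,\beta_1)$ and $(\beta,\beta_2)$ are nonnegative with sum zero, so both vanish.

### 8.1 Every term of the recursion comes from a move

All terms have dimension $\dim z-1$ by Proposition 7. We use induction on $\dim z$. Clause (R1) gives collapses, and (R3) does not occur by Lemma 6. In (R2), the term $s_\delta z$ appears only when $(\alpha,\delta)=1$, and then it is a shrink.

Now write $y=s_\delta z=(\mu,\nu,S)$ and $\alpha'=s_\delta\alpha$, so that $\delta$ is an ascent of $y$. Let $y'$ be a term of $\Pi(y,\alpha')$ with $\partial_\delta y'\neq0$. By induction, $y'$ comes from $y$ by a move. We must show that $\partial_\delta y'$ comes from $z$ by a move.

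**Case 1: $\delta$ is an ascent of $y'$.** None of the positive roots defining the move equals $\delta$:

- roots in the orthogonal set of $y$ or of $y'$ are real for that state;
- the root $\gamma$ of a split has type $\pm(1,-1)$ for $y$;
- a shrink with $\gamma=\delta$ would give $y'=z$, which has the wrong dimension.

So applying $s_\delta$ gives a move from $z$ to $s_\delta y'=\partial_\delta y'$.

**Case 2: $\delta$ has type $\pm(1,-1)$ for $y'$.** By symmetry, assume the type is $(1,-1)$. Then $\delta$ is orthogonal to all the roots of $y'$. Also $(\delta,\nu)\ge0$, since $\delta$ is an ascent of $y$.

*Suppose $y'$ is a collapse.* Then necessarily $y'=(\mu,\nu+\alpha',S\setminus\alpha')$, with $(\delta,\alpha')=-1$ and $\delta$ of type $(1,0)$ for $y$. So $\alpha=\alpha'+\delta$, and

$$\partial_\delta y'=(\mu-\delta,\ \nu+\alpha',\ (S\setminus\alpha')\cup\delta)=s_{\alpha'}z.$$

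This is a shrink of $z$.

*Suppose $y'=s_\gamma y$ is a shrink,* with $\alpha'=\gamma'+\gamma$. By (1), both entries of the type of $\gamma$ for $y$ are $0$ or $-1$. The condition $(\delta,s_\gamma\nu)=-1$ forces $(\gamma,\nu)=(\delta,\gamma)=-1$ and $(\delta,\nu)=0$. The condition $(\delta,s_\gamma\mu)=1$ then forces $(\gamma,\mu)=0$ and $(\delta,\mu)=1$.

By (1), $\gamma$ is orthogonal to $S\setminus\alpha'$. So the roots of $y'$ are $(S\setminus\alpha')\cup\gamma'$, and $\delta$ is orthogonal to them. Thus $\gamma',\gamma,\delta$ form an $A_3$ chain with sum $\alpha$, and $\gamma$ has type $(1,-1)$ for $z$. The state

$$\partial_\delta y'=(\mu-\delta,\ \nu+\gamma,\ (S\setminus\alpha')\cup\{\gamma',\delta\})$$

is the corresponding split of $z$.

*Suppose $y'$ is a split,* with middle root $\gamma$. Then $\gamma$ has type $(1,1)$ for $y'$. The types of $\delta$ for $y$ and $y'$ differ, so $(\delta,\gamma)\ne0$. Hence $\gamma+\delta$ or $\gamma-\delta$ is a root. This root pairs to $2$ with one of the coweights of $y'$, which is impossible.

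### 8.2 Every move of codimension one occurs exactly once

Let $y$ come from $z=(\mu,\nu,S)$ by a move, with $\dim y=\dim z-1$. We construct a curve $x(t)$ such that $x(0)\in Bx_y$ and, for $t\neq0$,

$$x(t)\in Bx_z,\qquad f_\alpha(x(t))=\text{const}\cdot t^{-1}.$$

This suffices. The curve shows that $Z(y)$ is a divisor in $Z(z)$. By (F3), $Z(z)$ is smooth along $Bx_y$, and no other $B$-stable divisor meets that orbit. So $-1$ is a positive integer multiple of the order of $f_\alpha$ along $Z(y)$, and that order is $-1$. By Proposition 7 and Lemma 3(2), $y$ has coefficient $1$ in the recursion.

*Collapse.* Take $x(t)=(p_\mu,\exp(e_{S\setminus\alpha}+t^{-1}e_\alpha)p_\nu)$. For the other collapse, translate this curve by $u_\alpha(-t^{-1})$.

*Shrink.* The root $\gamma$ is neither real nor orthogonal to $S$. By (2), it is an ascent of exactly one of $y$ and $z$. Call that state $w$.

The element $v$ of Lemma 4 for $w$ commutes with $e_\gamma$. It involves only positive roots that remain positive under $s_\gamma$, because $s_\gamma(\gamma+\beta)=\beta$ in the first case and $\tau\gamma\perp\gamma$ in the second. So $u_\gamma(t^{-1})x_w=\exp(-t^{-1}v)x_w$, and (3) gives

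$$u_{-\gamma}(t)\,x_w\in\gamma^\vee(t^{-1})\,U\,\dot s_\gamma x_w\qquad(t\ne0).$$

Hence $Z(w)\subseteq Z(s_\gamma w)$, and comparing dimensions gives $w=y$. Since $(\alpha,\gamma)=1$, the curve $x(t)=u_{-\gamma}(t)x_y$ has the required properties.

*Split.* By symmetry, assume $\gamma$ has type $(1,-1)$. The subgroup of type $A_3$ attached to $\beta_1,\gamma,\beta_2$ commutes with $\exp(e_{S\setminus\alpha})$. Its orbit through each coordinate of $x_z$ is a copy of $Gr(2,4)$. In a standard basis $v_1,\dots,v_4$, and up to the torus,

$$x_z=(\langle v_2,v_4\rangle,\langle v_3,v_4+v_1\rangle),\qquad x_y=(\langle v_2,v_4\rangle,\langle v_1+v_2,v_3+v_4\rangle).$$

Take $x(t)=(\langle v_2,v_4\rangle,\langle v_1+v_2+tv_3,\ v_3+v_4\rangle)$. The unipotent substitution $v_3\mapsto v_3-(v_1+v_2)/t$, $v_4\mapsto v_4+v_2/t$ carries it to $(\langle v_2,v_4\rangle,\langle v_3,v_4-t^{-1}v_1\rangle)$. So $x(t)\in Bx_z$, and $f_\alpha(x(t))$ is a constant times $t^{-1}$. ∎

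## References

- [AP] P. Achinger, N. Perrin, *Spherical multiple flags*, arXiv:1307.7236.
- [Bu] A. Buch, *Mutations of puzzles and equivariant cohomology of two-step flag varieties*, Ann. of Math. 182 (2015).
- [BKPT] A. Buch, A. Kresch, K. Purbhoo, H. Tamvakis, *The puzzle conjecture for the cohomology of two-step flag manifolds*, J. Algebraic Combin. 44 (2016).
- [BKT] A. Buch, A. Kresch, H. Tamvakis, *Gromov–Witten invariants on Grassmannians*, J. Amer. Math. Soc. 16 (2003).
- [CMP] P.-E. Chaput, L. Manivel, N. Perrin, *Quantum cohomology of minuscule homogeneous spaces II: Hidden symmetries*, arXiv:math/0609796.
- [CK] S.-I. Choi, J.-H. Kwon, *Crystals and Schur $P$-positive expansions*, arXiv (2017).
- [Co] I. Coskun, *A Littlewood–Richardson rule for two-step flag varieties*, Invent. Math. 176 (2009).
- [FP] W. Fulton, R. Pandharipande, *Notes on stable maps and quantum cohomology*, Proc. Sympos. Pure Math. 62 (1997).
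- [GM] J. Gandini, A. Maffei, *The Bruhat order on Hermitian symmetric varieties and on abelian nilradicals*, arXiv:1708.05523.
- [Gr] W. Graham, *Positivity in equivariant Schubert calculus*, Duke Math. J. 109 (2001).
- [IN] T. Ikeda, H. Naruse, *Excited Young diagrams and equivariant Schubert calculus*, Trans. Amer. Math. Soc. 361 (2009).
- [KP] B. Kim, R. Pandharipande, *The connectedness of the moduli space of maps to homogeneous spaces*, in Symplectic Geometry and Mirror Symmetry (2001).
- [Kn] A. Knutson, *Schubert calculus and shifting of interval positroid varieties*, arXiv (2014).
- [KT] A. Knutson, T. Tao, *Puzzles and (equivariant) cohomology of Grassmannians*, Duke Math. J. 119 (2003).
- [KrT] A. Kresch, H. Tamvakis, *Quantum cohomology of the Lagrangian Grassmannian*, J. Algebraic Geom. 12 (2003); *Quantum cohomology of orthogonal Grassmannians*, Compos. Math. 140 (2004).
- [LS] A. Lascoux, M.-P. Schützenberger, *Schubert polynomials and the Littlewood–Richardson rule*, Lett. Math. Phys. 10 (1985).
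- [LR] C. Li, V. Ravikumar, *Equivariant Pieri rules for isotropic Grassmannians*, arXiv:1406.4680.
- [M1] L. Mihalcea, *Positivity in equivariant quantum Schubert calculus*, Amer. J. Math. 128 (2006).
- [M2] L. Mihalcea, *On equivariant quantum cohomology of homogeneous spaces: Chevalley formulae and algorithms*, Duke Math. J. 140 (2007).
- [Pa] D. Panyushev, *On the orbits of a Borel subgroup in abelian ideals*, Transform. Groups 22 (2017).
- [RS] R. Richardson, T. Springer, *Combinatorics and geometry of $K$-orbits on the flag manifold*, Contemp. Math. 153 (1993).
- [RYY] C. Robichaux, H. Yadav, A. Yong, *Equivariant cohomology, Schubert calculus, and edge labeled tableaux*, arXiv:1908.11224.
- [Sm] E. Smirnov, *Resolutions of singularities for Schubert varieties in double Grassmannians*, Funct. Anal. Appl. 42 (2008).
- [St] J. Stembridge, *Shifted tableaux and the projective representations of symmetric groups*, Adv. Math. 74 (1989).
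- [TY] H. Thomas, A. Yong, *A combinatorial rule for (co)minuscule Schubert calculus*, Adv. Math. 222 (2009).
- [Va] R. Vakil, *A geometric Littlewood–Richardson rule*, Ann. of Math. 164 (2006).
- [Wo] D. Worley, *A theory of shifted Young tableaux*, Ph.D. thesis, MIT (1984).
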